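\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,enumitem}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cmp}{\mathsf C}
\newcommand{\cI}{\mathcal I_\Phi}
\newcommand{\cF}{\mathcal F}
\newcommand{\methodbox}[2]{\par\medskip\noindent
\fbox{\begin{minipage}{0.97\linewidth}\textbf{#1.}\par\smallskip #2\end{minipage}}\par\medskip}

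\title{Optimal Rates for Finding Stationary Points\\ with Noisy Comparison Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many noisy pairwise comparisons are needed to find an $\eps$-stationary point of a smooth nonconvex function on $\R^d$, in a model that contains those of Bradley--Terry and Thurstone. Chen, Scheinberg, and Xiong determined the cost of estimating the comparison gradient at one point. For optimization they gave upper bounds of order $d^2\eps^{-6}$ when the gradient is Lipschitz and $d^2\eps^{-5}$ when the Hessian is Lipschitz as well. We show that, for every $d\ge21$, the optimal numbers are $\Theta(d^2\eps^{-6})$ and $\Theta(d^2\eps^{-9/2})$, for deterministic and stochastic problems alike. With $p$ Lipschitz derivatives and a correspondingly smooth oracle, optimization takes $\Theta(d^2\eps^{-3-3/p})$ comparisons and estimation takes $\Theta(d^2\eps^{-2-2/p})$. The dimension does not have to grow as $\eps\to0$, but some restriction on it is necessary: the rate $\eps^{-6}$ can be beaten when $d\le5$. The lower bound rests on a recursive hard family. The same family shows that gradient descent is optimal already on $\R^8$, even among randomized methods that receive exact derivatives of all orders.
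\end{abstract}

\section{Introduction}\label{sec:intro}

We consider the search for an approximately stationary point of a smooth, possibly nonconvex function when all that can be observed is a noisy report of which of two points is better. Such reports come from human raters and automated judges, and they are usually described by the models of \citet{BT} and \citet{Thurstone}. We ask how many of them an optimization method must collect.

Our setting is that of \citet{CSX}. It covers the deterministic problem
\begin{equation}
 \min_{x\in\R^d}f(x)\tag{D}\label{eq:D}
\end{equation}
and the stochastic problem
\begin{equation}
 \min_{x\in\R^d}f(x),\qquad f(x):=\E_\xi[f(x;\xi)].\tag{S}\label{eq:S}
\end{equation}
Given $x$ and $y$, the oracle reports that $x$ is better with probability $\frac12+\Phi(f(y)-f(x))$, where $\Phi$ is a smooth odd function called the \emph{link}. In~\eqref{eq:S} it uses a fresh sample function in place of $f$. Comparisons cannot separate the scale of $f$ from that of $\Phi$. Stationarity is therefore measured by the \emph{comparison gradient} $G(x)=\gamma\nabla f(x)$, where $\gamma=\Phi'(0)$.

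The main result of \citep{CSX} concerns a single point $x$. Estimating $G(x)$ to mean-squared error $\eps^2$ takes $\Theta(d^2\eps^{-4})$ comparisons under a Lipschitz gradient, and $\Theta(d^2\eps^{-3})$ when the Hessian is also Lipschitz. A stochastic gradient method built on this estimator reaches $\|G(x)\|\le\eps$ after $O(d^2\eps^{-6})$ and $O(d^2\eps^{-5})$ comparisons, respectively. The same orders are known for noisy function values \citep{ACPT}.

A lower bound at one point does not settle the cost of optimization, because a method can reuse what it has learned or try to skip ahead. The closest lower bound for optimization that we know of is due to \citet{Chayti}. It uses convex instances and is of order $d^2\eps^{-4}$ under a Lipschitz gradient. Those authors leave open whether it can be multiplied by the number of descent steps.

Such products are known for other oracles. \citet{CDHS} proved that $\Omega(\eps^{-1-1/p})$ exact queries are needed when the $p$th derivative is Lipschitz. \citet{XY} combined their construction with an estimation task at each step to obtain $\Omega(d\eps^{-4})$ for stochastic function values with reusable samples. These proofs spend a new orthogonal direction on every step, so the dimension must be polynomial in $1/\eps$. \citet{ZhangBalls} need only logarithmic dimension, for nonsmooth problems on a ball.

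In fixed dimension, much of what is known points the other way. On the unit cube, the rate $\eps^{-2}$ of gradient descent can be beaten in every fixed dimension \citep{Vavasis,BM}. On $\R^2$ the optimal rate with exact values is $\eps^{-1}$ \citep{HZ}. To our knowledge, no lower bound beyond order $\eps^{-1}$ was known for exact values and gradients on $\R^d$ with $d$ fixed; see the tables in \citep{ZSS}.

We are thus led to two questions.
\begin{enumerate}
\item[Q1.] \emph{What is the optimal number of comparisons for finding a point with $\|G(x)\|\le\eps$?}
\item[Q2.] \emph{How large must the dimension be for this number to be needed?}
\end{enumerate}

\subsection{Outline and contributions}

Section~\ref{sec:model} defines the oracle and the problem classes, which are indexed by the number $p$ of Lipschitz derivatives. The two classes of \citep{CSX} are $p=1$ and $p=2$.

In Section~\ref{sec:estimation} we extend the estimation rates of \citep{CSX} to every $p$. For $p=2$ we also sharpen their upper bound, so that it matches their lower bound in the problem parameters once $d$ is large.

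In Section~\ref{sec:lower} we prove our main result: every method needs $\Omega(d^2\eps^{-3-3/p})$ comparisons to find an $\eps$-stationary point, for every $d\ge21$. In Section~\ref{sec:opt} we give a method that attains this bound. Together these answer Q1 for $d\ge21$. The bound $d^2\eps^{-6}$ of \citep{CSX} is optimal, and their bound $d^2\eps^{-5}$ improves to $d^2\eps^{-9/2}$. Table~\ref{tab:results} collects the rates.

The answer to Q2 is that an absolute constant suffices. One would like the lower bound to hold for all $d$, but we show in Section~\ref{sec:lowdim} that this is false for $p=1$ and $d\le5$. We do not determine the exact threshold, or the rates for $d\le20$. Our constants do not depend on $d$, but they are extremely large or small, and we have not tried to optimize them.

Section~\ref{sec:other} gives two further uses of the hard family. The bound of \citet{CDHS} holds for every $d\ge8$, and the gap left by \citet{Chayti} for nonsmooth objectives closes in a range of parameters.

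\begin{table}[htbp]
\centering\small
\caption{Numbers of comparisons in problems~\eqref{eq:D} and~\eqref{eq:S}.}
\label{tab:results}
\medskip
\begin{tabular}{@{}llll@{}}
\toprule
Smoothness & Known sufficient & Known necessary & This paper\\
\midrule
\multicolumn{4}{@{}l}{\emph{Estimating $G(x)$, for $d\ge1$}}\\
$p\in\{1,2\}$ & $O(d^2\eps^{-2-2/p})$ \citep{CSX} & $\Omega(d^2\eps^{-2-2/p})$ \citep{CSX} & sharper constant for $p=2$\\
$p\ge3$ & & & $\Theta(d^2\eps^{-2-2/p})^\dagger$\\
\addlinespace
\multicolumn{4}{@{}l}{\emph{Finding an $\eps$-stationary point, for $d\ge21$}}\\
$p=1$ & $O(d^2\eps^{-6})$ \citep{CSX} & $\Omega(d^2\eps^{-4})$ \citep{Chayti} & $\Theta(d^2\eps^{-6})$\\
$p=2$ & $O(d^2\eps^{-5})$ \citep{CSX} & & $\Theta(d^2\eps^{-9/2})$\\
$p\ge3$ & & & $\Theta(d^2\eps^{-3-3/p})^\dagger$\\
\bottomrule
\end{tabular}

\smallskip
{\footnotesize $^\dagger$The upper bound assumes that $\Phi$ has $p+1$ bounded derivatives.}
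\end{table}

\subsection{Notation}

Vectors carry the Euclidean norm, and the $k$th derivative $\nabla^kf$ carries the operator norm. The letters $c$ and $C$ denote positive absolute constants, and $c_p$ and $C_p$ denote constants that depend only on $p$; their values may change between occurrences. The phrase ``for small $\eps$'' means $\eps\le\eps_0$, where $\eps_0>0$ may depend on the parameters of the oracle and of the problem class, but not on $d$. Logarithms are natural.

\section{Comparison oracles and problem classes}\label{sec:model}

\subsection{Smooth comparisons}

\begin{definition}[Smooth comparison oracle \citep{CSX}]\label{def:oracle}
Let $\Phi:\R\to[-\frac12,\frac12]$ be odd and three times differentiable, with $\Phi'(0)=\gamma>0$ and $|\Phi'''|\le M_\phi$. Using fresh randomness at each call, the oracle returns $\cmp(x,y)\in\{-1,1\}$ with
\[
 \mathbb P(\cmp(x,y)=1)=\tfrac12+\Phi(f(y)-f(x)).
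\]
In~\eqref{eq:S}, each call draws a new $\xi$ and applies this rule to $f(\cdot;\xi)$. The link may then depend on $\xi$, but $\gamma$ and $M_\phi$ may not. A point $x$ is \emph{$\eps$-stationary} if $G(x):=\gamma\nabla f(x)$ has norm at most $\eps$.
\end{definition}

A \emph{comparison-based algorithm} draws a random seed, makes $T$ comparisons, and returns a point. Each query and the output are measurable functions of the seed and the earlier responses. They may lie anywhere in $\R^d$. In our lower bounds the algorithm may know $\Phi$.

The lower bounds depend on the link through the largest Fisher information that a comparison carries about the gap. Let $\cI$ be the smallest constant such that
\[
 \Phi'(t)^2\le\cI\bigl(\tfrac14-\Phi(t)^2\bigr)\qquad\text{for all }t\in\R.
\]
The Bradley--Terry link $\Phi(t)=\frac12\tanh(2\gamma t)$ has $\cI=4\gamma^2$. The following lemma is proved in the appendix.

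\begin{lemma}\label{lem:link}
Every link in Definition~\ref{def:oracle} satisfies $|\Phi'(t)-\gamma|\le\frac12M_\phi t^2$ and $\cI\le10M_\phi^{2/3}$. Moreover, for all $s,t\in\R$,
\begin{equation}\label{eq:sqrt}
 \sum_{b=\pm1}\Bigl(\sqrt{\tfrac12+b\Phi(s)}-\sqrt{\tfrac12+b\Phi(t)}\Bigr)^2\le\frac{\cI}{4}(s-t)^2.
\end{equation}
\end{lemma}

\subsection{Problem classes}

Fix an integer $p\ge1$ and positive numbers $L_1,\dots,L_p,\sigma,\Delta$.

\begin{assumption}[Smoothness of order $p$]\label{ass:f}
For almost every $\xi$ and each $k\le p$, the derivative $\nabla^kf(\cdot;\xi)$ exists and is $L_k$-Lipschitz. With $q:=\max\{3,p+1\}$, we have $\E_\xi\|\nabla f(x;\xi)\|^q\le\sigma^q$ for all $x$. Finally, $f(0)-\inf f\le\Delta$.
\end{assumption}

Let $\cF_p$ be the class of problems~\eqref{eq:S} that satisfy Assumption~\ref{ass:f}. A problem~\eqref{eq:D} is the special case $f(\cdot;\xi)=f$. For $p\le2$ these are the hypotheses used for optimization in \citep[Section~5]{CSX}. They allow differentiation under the expectation, so $\nabla^kf$ is $L_k$-Lipschitz too. The next assumption is used only in the upper bounds, and it holds for the Bradley--Terry and Thurstone links.

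\begin{assumption}[Smoothness of the link]\label{ass:link}
If $p\ge3$, the derivatives of $\Phi$ of orders $1,\dots,p+1$ exist and are bounded by a constant $M$.
\end{assumption}

\section{Estimating the comparison gradient}\label{sec:estimation}

We combine the random-direction estimator of \citep{CSX} with a finite difference of order $p$. Higher-order differences and kernels are classical for noisy function values \citep{PT,ACPT}, where their dependence on $d$ was recently shown to be optimal for strongly convex problems \citep{ZhangSharp}.

\methodbox{Comparison estimator of order $p$}{%
Given $x\in\R^d$ and $h>0$, draw $u$ uniformly from the unit sphere. With $a_j:=(-1)^{j-1}\binom pj$, make $p$ comparisons and return
\[
 \hat g_h(x):=\frac d{2h}\sum_{j=1}^p\frac{a_j}{j}\,\cmp(x,x+jhu)\,u.
\]}

\begin{theorem}\label{thm:estimator}
Let Assumptions~\ref{ass:f} and~\ref{ass:link} hold. There is $h_0>0$, independent of $d$, such that for all $x$ and all $h\le h_0$,
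\[
 \|\hat g_h(x)\|\le C_p\frac dh\qquad\text{and}\qquad\|\E\hat g_h(x)-G(x)\|\le C_p\bar Lh^p.
\]
Here $\bar L:=\gamma L_1$ if $p=1$, and $\bar L:=\gamma L_2+M_\phi\sigma^3/d$ if $p=2$. If $p\ge3$, then $\bar L\ge\gamma L_p$ is a constant that depends only on $p,M,\sigma,L_1,\dots,L_p$.
\end{theorem}

We first record two interpolation bounds. The second is used in Section~\ref{sec:opt}. For $0<\beta\le\frac12$, let
\[
 \omega_j:=\prod_{0\le i\le p,\ i\ne j}\frac{\beta-i}{j-i},\qquad j=0,\dots,p,
\]
be the Lagrange weights at $\beta$ for the nodes $0,\dots,p$. Then $0\le\omega_0\le1-\beta$, and $|\omega_j|\le C_p\beta$ for $j\ge1$.

\begin{lemma}\label{lem:interp}
If the $(p-1)$st derivative of $g:[0,p]\to\R^d$ is $L$-Lipschitz, then
\[
 \Bigl\|\sum_{j=1}^pa_jg(j)-g(0)\Bigr\|\le C_pL
 \qquad\text{and}\qquad
 \Bigl\|\sum_{j=0}^p\omega_jg(j)-g(\beta)\Bigr\|\le C_p\beta L.
\]
\end{lemma}
\begin{proof}
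Both expressions vanish for polynomials of degree less than $p$. We may therefore subtract from $g$ its Taylor polynomial of degree $p-1$ at $0$. Then $\|g(s)\|\le Ls^p/p!$, and both bounds follow term by term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimator}]
The first bound is immediate. For the second, put $\phi(v):=\Phi(f(x+v;\xi)-f(x;\xi))$, and let $w$ be uniform on the unit ball. The divergence theorem gives $\frac dr\E_u[\phi(ru)u]=\E_w\nabla\phi(rw)$ for $r>0$ \citep[Lemma~2.1]{FKM}. Hence
\[
 \E\hat g_h(x)=\E_{\xi,w}\sum_{j=1}^pa_j\nabla\phi(jhw),\qquad G(x)=\E_\xi\nabla\phi(0).
\]
Write $g:=\nabla f(x;\xi)$.

Let $p\ge3$ and $h\le1/p$. By the chain rule, $\nabla^p\phi$ is Lipschitz on the unit ball with constant at most $M'(1+\|g\|)^{p+1}$, where $M'$ depends only on $p,M,L_1,\dots,L_p$. Apply Lemma~\ref{lem:interp} to $s\mapsto\nabla\phi(shw)$ and average over $\xi$ and $w$.

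Now let $p\le2$, and write $\nabla\phi(v)=\gamma\nabla f(x+v;\xi)+R(v)$. By Lemma~\ref{lem:interp}, the first term contributes at most $C\gamma L_ph^p$ to the bias. The gap $f(x+v;\xi)-f(x;\xi)$ is within $\frac12L_1\|v\|^2$ of $\langle g,v\rangle$, so Lemma~\ref{lem:link} gives
\[
 \|R(v)\|\le M_\phi\bigl(\langle g,v\rangle^2+L_1^2\|v\|^4\bigr)\bigl(\|g\|+L_1\|v\|\bigr).
\]
Since $\E_w\langle g,w\rangle^2\le\|g\|^2/d$, the remainder contributes at most
\[
 CM_\phi\bigl(\sigma^2h^2/d+L_1^2h^4\bigr)(\sigma+L_1h).
\]
This is at most $C\bar Lh^p$ when $h$ is below a threshold that does not depend on $d$.
\end{proof}

\begin{corollary}\label{cor:estimation}
Under Assumption~\ref{ass:link} and for small $\eps$, let $T$ be the least number of comparisons with which $G(x)$ can be estimated to mean-squared error $\eps^2$ on all of $\cF_p$. Then
\[
 c_p\,d^2(\gamma L_p)^{2/p}\eps^{-2-2/p}\le T\le C_p\,d^2\bar L^{2/p}\eps^{-2-2/p}.
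\]
\end{corollary}
\begin{proof}
For the upper bound, take $h=(c_p\eps/\bar L)^{1/p}$ and average $\lceil C_pd^2/(h\eps)^2\rceil$ independent estimates.

For the lower bound we use the functions $f_\theta(z)=\langle\theta,z-x\rangle/(1+\|z-x\|^2/\rho^2)$ with $\|\theta\|\le R$. By \citep[Lemma~4.5]{CSX}, if $R\rho\le\min\{1/(8\gamma),\sqrt{2\gamma/M_\phi}\}$, then every estimator has mean-squared error at least $\gamma^2d^2/(22\gamma^2\rho^2T+10d^2/R^2)$ on one of them. With $R=4\eps/\gamma$, this forces $T\ge cd^2/(\rho\eps)^2$. By scaling, $\|\nabla^kf_\theta\|\le C_pR\rho^{1-k}$ for $0\le k\le p+1$. Hence, with $\rho=(C_pR/L_p)^{1/p}$ and for small $\eps$, the condition on $R\rho$ holds and every $f_\theta$ lies in $\cF_p$.
\end{proof}

\begin{remark}
For $p=2$, the upper bound in \citep{CSX} is of order $d^2(\gamma L_2+M_\phi\sigma^3)\eps^{-3}$. Corollary~\ref{cor:estimation} divides the second term by $d$. The two bounds of the corollary then agree up to an absolute constant whenever $d\ge M_\phi\sigma^3/(\gamma L_2)$.
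\end{remark}

\section{How many comparisons are necessary}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $p\ge1$ and $d\ge21$, and consider any oracle in Definition~\ref{def:oracle}. For small $\eps$, suppose that a comparison-based algorithm makes $T$ comparisons and returns an $\eps$-stationary point with probability at least $\frac13$ on every deterministic problem in $\cF_p$. Then
\[
 T\ge c_p\,\frac{d^2\,\Delta\,L_p^{3/p}}{\cI}\Bigl(\frac\gamma\eps\Bigr)^{3+3/p}.
\]
\end{theorem}

We construct a random function in which order $N$ small estimation problems must be solved one after another, and we show that their costs add. We then rescale the function into $\cF_p$.

Hiding a long descending path is the basis of the planar lower bounds in \citep{Vavasis,BM,HZ}, and using a coordinate as a clock is familiar from local search \citep{SZhang}. A well that moves in a fresh random direction at each step appears in \citep{XY}, in high dimension. The main new element here is the recursion in Section~\ref{sec:family}, which reuses the same coordinates at every scale and loses only a constant factor in total.

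\subsection{A hard family}\label{sec:family}

Let $m:=d-1$, and write $x=(t,z)\in\R\times\R^m$. We refer to $t$ as time. Our function will be essentially $t-H(t,z)$, where $H(t,\cdot)$ is a sum of radial bumps that we call wells. Away from the innermost well the function increases with time, so descent leads back to the start. The innermost well deepens at rate $2$, so the function decreases along it.

Smoothness forces a well of depth $\lambda$ to have radius at least of order $\sqrt\lambda$. A single deep well could therefore be tracked cheaply at that coarse resolution. To prevent this, we repeatedly widen the well into a much larger room, run a smaller copy of the construction inside the room, and close the room around the point where the copy ends. To find where the deep well resumes, an algorithm must follow the copy or guess.

\paragraph{Wells and keys.}
Fix a $C^\infty$ function $\chi$ with $\chi=1$ on $(-\infty,\frac12]$, $\chi=0$ on $[1,\infty)$, and $\chi'<0$ on $(\frac12,1)$. Put
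\[
 W_{v,s}(z):=\chi(\|z-v\|/s).
\]
We call $wW_{v,s}$ a \emph{well} with depth $w\ge0$, center $v$, and radius $s$. Its \emph{support} is the closed ball of radius $s$ about $v$. Its \emph{floor} is the concentric ball of radius $s/2$, on which it is constant.

A \emph{key} is a uniform random point $\theta$ of the cube $[-m^{-1/2},m^{-1/2}]^m$, so $\|\theta\|\le1$. All keys below are independent. The unit ball of $\R^m$ has volume at most $(2\pi e/m)^{m/2}$, and therefore
\begin{equation}\label{eq:smallball}
 \mathbb P(\|\theta-z\|\le s)\le(3s)^m\qquad\text{for all }z\in\R^m,\ s>0.
\end{equation}

\paragraph{Scales.}
Let $\Lambda$ be a sufficiently large absolute constant, and let $N\ge\Lambda^2$. Define $\lambda_J:=N$ and $\lambda_{\ell-1}:=\lambda_\ell^{0.81}$, with $J\ge1$ chosen so that $\Lambda\le\lambda_0<\Lambda^2$. For each fixed $a>0$, the sum $\sum_\ell\lambda_\ell^{-a}$ tends to zero as $\Lambda\to\infty$, uniformly in $N$. Put
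\[
 \rho_\ell:=\lambda_\ell^{0.501},\qquad r_\ell:=\lambda_\ell^{0.805},\qquad R_\ell:=6r_{\ell-1}.
\]
Since $r_{\ell-1}=\lambda_\ell^{0.65205}$, for $\ell\ge1$ we have
\begin{equation}\label{eq:scales}
 3\rho_{\ell-1}\le\rho_\ell\le r_{\ell-1},\qquad R_\ell\le r_\ell\le\frac{\lambda_{\ell-1}}4,\qquad
 \max\Bigl\{\frac{\rho_\ell}{r_{\ell-1}},\frac{r_{\ell-1}}{r_\ell}\Bigr\}\le\lambda_\ell^{-0.151}.
\end{equation}
Let
\[
 n_\ell:=\lfloor\lambda_\ell/\lambda_{\ell-1}\rfloor,\qquad\tau_0:=\lambda_0,\qquad\tau_\ell:=n_\ell(\tau_{\ell-1}+3r_\ell),\qquad K:=n_1\cdots n_J.
\]
We have $\tau_\ell/\lambda_\ell\le\tau_{\ell-1}/\lambda_{\ell-1}+3\lambda_\ell^{-0.005}$ and $n_\ell\ge(1-\lambda_\ell^{-0.19})\lambda_\ell/\lambda_{\ell-1}$. Hence
\begin{equation}\label{eq:counts}
 \tau_\ell\le2\lambda_\ell,\qquad n_1\cdots n_\ell\le\lambda_\ell,\qquad K\ge N/(2\Lambda^2).
\end{equation}

\paragraph{Blocks.}
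A \emph{block of level $\ell$} is a random smooth function $H$ on $[0,\tau_\ell]\times\R^m$, defined recursively below. It has the following three properties.
\begin{enumerate}[label=(B\arabic*),leftmargin=3em]
\item At each time, $H(t,\cdot)$ is a sum of wells whose depths add up to $D(t):=\lambda_\ell+2t$.
\item All these wells are supported in $\{\|z\|\le2r_\ell\}$.
\item Near $t=0$ we have $H=D(t)W_{0,\rho_\ell}$. Near $t=\tau_\ell$ we have $H=D(t)W_{r_\ell\theta,\rho_\ell}$, where $\theta$ is a key called the \emph{last key} of the block.
\end{enumerate}
In a time interval of length $\tau$ that starts at $t_1$, we write
\[
 \alpha:=1-\chi\Bigl(\frac{t-t_1}{\tau}+\frac14\Bigr).
\]
Thus $\alpha$ increases from $0$ to $1$ and is constant near both ends of the interval.

A block of level $0$ is called a \emph{leaf}. It has one key $\theta$, and on $[0,\tau_0]$ it equals $D(t)W_{\alpha r_0\theta,\rho_0}$.

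A block of level $\ell\ge1$ consists of $n_\ell$ consecutive \emph{stages} of length $\tau_{\ell-1}+3r_\ell$. Stage $j$ has a key $\theta_j$ and an independent block $H'$ of level $\ell-1$, whose last key we denote by $\theta'$. Let $t_0$ be the time at which the stage starts, let $\theta_0:=0$, and put
\[
 v:=r_\ell\theta_{j-1},\qquad v':=v+r_{\ell-1}\theta',\qquad A:=D(t_0+r_\ell)-\lambda_{\ell-1}.
\]
The stage has four phases. The second has length $\tau_{\ell-1}$, and the others have length $r_\ell$.
\begin{align*}
 &\text{\emph{Opening:}}&H&=A\,W_{v,\,(1-\alpha)\rho_\ell+\alpha R_\ell}+(D-A)\,W_{v,\,(1-\alpha)\rho_\ell+\alpha\rho_{\ell-1}}.\\
 &\text{\emph{Recursion:}}&H&=A\,W_{v,R_\ell}+H'(t-t_0-r_\ell,\,z-v).\\
 &\text{\emph{Closing:}}&H&=(1-\alpha)A\,W_{v,R_\ell}+\alpha A\,W_{v',\rho_\ell}+(D-A)\,W_{v',\rho_{\ell-1}}.\\
 &\text{\emph{Moving:}}&H&=A\,W_{v_\alpha,\rho_\ell}+(D-A)\,W_{v_\alpha,\,(1-\alpha)\rho_{\ell-1}+\alpha\rho_\ell},
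\end{align*}
where $v_\alpha:=(1-\alpha)v'+\alpha r_\ell\theta_j$. The first well in the recursion and closing phases is the \emph{room} of the stage. Its floor has radius $3r_{\ell-1}$, whereas the other wells of these two phases are supported within distance $2r_{\ell-1}$ of $v$.

Throughout the stage, $D(t)-A=\lambda_{\ell-1}+2(t-t_0-r_\ell)$. Together with (B3) for $H'$, this shows that consecutive formulas agree near each junction, so $H$ is smooth. Properties (B1)--(B3) follow by induction from~\eqref{eq:scales}, with last key $\theta_{n_\ell}$. By~\eqref{eq:scales} and~\eqref{eq:counts}, throughout the stage we also have
\begin{equation}\label{eq:depths}
 0\le A\le5\lambda_\ell,\qquad\rho_\ell\le D(t)-A\le6\lambda_{\ell-1}.
\end{equation}

\paragraph{The function.}
Let $H$ be a block of level $J$, which contains $K$ leaves. Let $v_*$ be $r_J$ times its last key. Fix a smooth nondecreasing function $\nu$ with $|\nu|\le2$ that equals $t$ on $[-1,1]$ and is constant on each of $(-\infty,-2]$ and $[2,\infty)$. Define
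\[
 F_0(t,z):=\begin{cases}
 2\nu(t)-t-(N+2\nu(t))\,W_{0,\rho_J}(z),&t\le0,\\
 t-H(t,z),&0\le t\le\tau_J,\\
 t-(N+2\tau_J+2\nu(t-\tau_J))\,W_{v_*,\rho_J}(z),&t\ge\tau_J.
 \end{cases}
\]
By (B3), this function is smooth. The hard function and its \emph{end region} are
\[
 F(t,z):=F_0(t,z)+\kappa\sqrt{1+\|z\|^2},\qquad E:=\{(t,z):t\ge\tau_J,\ \|z-v_*\|\le\rho_J\},
\]
where the absolute constant $\kappa\in(0,1)$ is chosen in the next proof.

\begin{lemma}\label{lem:gradient}
There is an absolute constant $\mu>0$ such that, for all values of the keys, $\|\nabla F\|\ge\mu$ outside $E$.
\end{lemma}
\begin{proof}
By compactness, $|1-2\chi|+|\chi'|\ge c_\chi$ on $\R$ for some $c_\chi\in(0,1]$. Let $V:=4\max|\chi'|$ and $\mu_0:=c_\chi/(V+2)$. We show by induction on the level that every block satisfies $\|\nabla(t-H)\|\ge\mu_0$.

First consider two concentric wells,
\begin{equation}\label{eq:concentric}
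 H=w_1W_{v(t),s_1(t)}+w_2(t)W_{v(t),s_2(t)},
\end{equation}
where $w_1\ge0$ is constant, $\dot w_2=2$, $w_2\ge s_2$, and $\|\dot v\|+|\dot s_k|\le V$ for $k=1,2$. Let $y_k:=\|z-v\|/s_k$. The gradients of the two wells in $z$ point in the same direction, so
\[
 \|\nabla_zH\|=\sum_{k=1,2}\frac{w_k}{s_k}|\chi'(y_k)|\ge|\chi'(y_2)|.
\]
Wherever $\chi'(y_k)\ne0$ we have $y_k\le1$, and hence $|\partial_ty_k|\le V/s_k$. It follows that $|\partial_tH-2\chi(y_2)|\le V\|\nabla_zH\|$. Therefore
\[
 c_\chi\le|1-2\chi(y_2)|+|\chi'(y_2)|\le|1-\partial_tH|+(V+1)\|\nabla_zH\|\le(V+2)\|\nabla(t-H)\|.
\]
Leaves, opening phases, and moving phases are of the form~\eqref{eq:concentric}. Indeed, $w_2\ge s_2$ holds in a leaf because $\lambda_0\ge\rho_0$, and in a stage by~\eqref{eq:depths}. In each such interval, the center moves by at most three times its length and each radius changes by at most its length.

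In a recursion phase, the room is constant on $\{\|z-v\|<3r_{\ell-1}\}$, and the induction hypothesis applies there. Elsewhere $H'$ vanishes and $\partial_tH=0$.

In a closing phase, on $\{\|z-v'\|<\rho_\ell/2\}$ we have $H=A+(D-A)W_{v',\rho_{\ell-1}}$. Up to a constant, this is again of the form~\eqref{eq:concentric}. Elsewhere the third well vanishes, and
\[
 \partial_tH=\dot\alpha A\,(W_{v',\rho_\ell}-W_{v,R_\ell})\le0,
\]
because the support of $W_{v',\rho_\ell}$ lies in the floor of the room. So $\partial_t(t-H)\ge1$ there. This completes the induction.

Take $\kappa:=\mu_0/2$ and $\mu:=\kappa/2$. For $0\le t\le\tau_J$ we obtain $\|\nabla F\|\ge\mu_0-\kappa\ge\mu$. For $t\ge\tau_J$ and outside $E$, we have $\partial_tF=1$. For $t\le0$, we have $\partial_tF=-1$ when $\|z\|\le\rho_J/2$. When $t\le0$ and $\|z\|>\rho_J/2$, the function $F_0$ is nondecreasing in $\|z\|$, so the radial derivative of $F$ is at least $\kappa/\sqrt2$.
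\end{proof}

The size of $F$ and of its derivatives is controlled by the next lemma, which we prove in the appendix.

\begin{lemma}\label{lem:smooth}
There are constants $\Gamma_k$, depending only on $k$, such that for all values of the keys,
\[
 F(0)-\inf F\le3N,\qquad\|\nabla F\|\le\Gamma_1N^{0.499},\qquad\|\nabla^kF\|\le\Gamma_k\quad(k\ge2).
\]
\end{lemma}

\subsection{Cutting the function at a leaf}

We regard all blocks as intervals of the time axis of $F$, closed on the left and open on the right. Fix a leaf $i$. Let $I_0\subset I_1\subset\dots\subset I_J$ be the intervals of the blocks that contain it, with $I_J$ enlarged to $[0,\infty)$. For $t\ge\min I_0$, let $\ell_i(t)$ be the least $\ell$ with $t\in I_\ell$. Define the \emph{weight} of a point $x=(t,z)$ by
\[
 \pi_i(x):=\lambda_{\ell_i(t)}^{-1.01}\quad\text{if }t\ge\min I_0,\qquad\pi_i(x):=0\quad\text{otherwise}.
\]
For given $t$ and $\ell$, the leaves with $\ell_i(t)=\ell$ all lie in one block of level $\ell$. By~\eqref{eq:counts}, there are at most $\lambda_\ell$ of them. Hence
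\begin{equation}\label{eq:weights}
 \sum_{i=1}^K\pi_i(x)\le\sum_\ell\lambda_\ell^{-0.01}\le1\qquad\text{for every }x.
\end{equation}

A key first enters $F$ in its own moving phase or leaf. Call it \emph{old} if that interval precedes leaf $i$, and \emph{new} otherwise. In particular, the key of leaf $i$ is new.

Define $F_i:=F$ at all times before the end of $I_0$. At later times, obtain $F_i$ from $F$ by removing all wells except the rooms of the stages that contain leaf $i$. The function $F_i$ is only an auxiliary source of answers, and it need not be continuous in $t$.

\begin{lemma}\label{lem:cut}
Fix a leaf $i$ with key $\theta$, the old keys, and a point $x=(t,z)$. Probabilities refer to the new keys.
\begin{enumerate}[label=(\roman*)]
\item The value $F_i(x)$ depends on the new keys only through $\theta$, and only if $t\in I_0$. Moreover, $\|\nabla_\theta F_i(x)\|^2\le C\pi_i(x)$.
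\item If $\ell_i(t)=\ell\ge1$, then $|F(x)-F_i(x)|\le6\lambda_\ell$. The probability that $z$ lies in the support of a removed well is at most $(18\lambda_\ell^{-0.151})^m$.
\item We have $\mathbb P(x\in E)\le(3N^{-0.304})^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Before $I_0$, only old keys enter $F$. The rooms of the stages that contain leaf $i$ have centers determined by old keys, and their depths are not random. So $\theta$ is the only new key in $F_i$, and it enters only during $I_0$. There $\|\nabla_\theta F_i\|\le C\lambda_0r_0/\rho_0$ and $\pi_i=\lambda_0^{-1.01}$. The bound follows because $\lambda_0<\Lambda^2$.

(iii) The last key of the top block is new, and $\rho_J/r_J=N^{-0.304}$. Apply~\eqref{eq:smallball}.

(ii) For $t\ge\tau_J$ the only removed well has depth at most $6N$, and the claim follows from~(iii). Let $t<\tau_J$. The blocks of level above $\ell$ are then in the recursion phases that contain leaf $i$, and their rooms are kept. Thus all removed wells belong to the block $I_\ell$, and their total depth is at most $5\lambda_\ell$ by (B1). The origin of this block in $\R^m$ is determined by old keys, and we measure $z$ from it. Let leaf $i$ lie in stage $j_0$ of the block, and let $t$ lie in stage $j$. Then $j\ge j_0$, and there are two cases.

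Suppose that $j>j_0$ and that $t$ is in one of the first three phases. All removed wells are supported within distance $R_\ell$ of $r_\ell\theta_{j-1}$, and $\theta_{j-1}$ is new. By~\eqref{eq:smallball}, the probability is at most $(18r_{\ell-1}/r_\ell)^m$.

Otherwise, $t$ is in a moving phase or in the closing phase of stage $j_0$. All removed wells are then supported within distance $\rho_\ell$ of
\[
 (1-a)(r_\ell\theta_{j-1}+r_{\ell-1}\theta')+a\,r_\ell\theta_j,
\]
where $a=\alpha$ in a moving phase and $a=0$ in the closing phase. The keys $\theta'$ and $\theta_j$ are both new, and one of them has a coefficient of at least $r_{\ell-1}/2$. Conditioning on all other keys, we obtain the bound $(6\rho_\ell/r_{\ell-1})^m$.

In both cases,~\eqref{eq:scales} completes the proof.
\end{proof}

For $m\ge20$ we have $0.151m\ge3.01+0.0005m$. Since $\Lambda$ is large, Lemma~\ref{lem:cut} then gives
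\begin{equation}\label{eq:hidden}
 \E\bigl[(F(x)-F_i(x))^2\bigr]\le e^{-m}\pi_i(x)\qquad\text{and}\qquad\mathbb P(x\in E)\le e^{-m}
\end{equation}
for every fixed $x$. This is where the condition $d\ge21$ arises.

\subsection{An information bound}

\begin{proposition}\label{prop:info}
Let $d\ge21$, $N\ge\Lambda^2$, and $\eta>0$. Suppose that an algorithm makes $T$ comparisons on the random function $\eta F$ and returns a point of $E$ with probability at least $\frac13$. Then
\[
 T\ge c\,\frac{d^2N}{\cI\,\eta^2}.
\]
\end{proposition}

Before the proof, we recall two standard inequalities. The first is the logarithmic Sobolev inequality of \citet{Gross}. It states that $\operatorname{Ent}(g^2)\le2\E\|\nabla g\|^2$ for Lipschitz functions $g$ of a standard Gaussian vector, where $\operatorname{Ent}(Y):=\E[Y\log Y]-\E Y\log\E Y$. A key is the image of such a vector under an $m^{-1/2}$-Lipschitz map, built from the normal distribution function in each coordinate. Hence, for Lipschitz functions of a key,
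\begin{equation}\label{eq:lsi}
 \operatorname{Ent}_\theta(g^2)\le\frac2m\,\E_\theta\|\nabla g\|^2.
\end{equation}
We use it to bound mutual information by Fisher information, as in \citep{ALPC}. The second is Fano's inequality: for probability measures $\mathbb Q,\bar{\mathbb Q}$ and an event $\mathcal B$,
\begin{equation}\label{eq:fano}
 \mathbb Q(\mathcal B)\log\frac1{\bar{\mathbb Q}(\mathcal B)}\le\mathrm{KL}(\mathbb Q\,\|\,\bar{\mathbb Q})+\log2.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:info}]
\emph{Step 1: a leaf that receives little weight.}
Give a comparison of $x$ and $y$ the weight $\pi_i(x)+\pi_i(y)$. By~\eqref{eq:weights}, there is a leaf $i$ for which the expected total weight is at most $2T/K$. Put $B:=20T/K$. We modify the algorithm as follows. From the first comparison that would take the total above $B$ onwards, it compares the point $(-1,0)$, which has weight zero, with itself. The modified algorithm never exceeds the budget $B$, whatever the responses are. By Markov's inequality, it returns a point of $E$ with probability at least $\frac13-\frac1{10}>\frac15$.

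We will show that this probability is at most $\frac15$ if
\begin{equation}\label{eq:budget}
 \cI\eta^2B\le\delta m^2,
\end{equation}
where $\delta>0$ is a small absolute constant. So~\eqref{eq:budget} must fail, and~\eqref{eq:counts} gives the proposition.

Assume~\eqref{eq:budget}, and fix the seed and the old keys. The queries $(x_k,y_k)$ and the output $\hat x$ are now functions of the responses $b=(b_1,\dots,b_T)$. Let $\vartheta$ be the collection of new keys, which includes the key $\theta$ of leaf $i$. Let $p_k$ and $q_k$ be the conditional laws of $b_k$ given the earlier responses when the oracle uses $\eta F$ and $\eta F_i$, respectively. Let $P_\vartheta=\prod_kp_k$ and $Q_\theta=\prod_kq_k$ be the resulting laws of $b$. Finally, let $\mathbb Q$ be the joint law of $(\vartheta,b)$ when $b\sim Q_\theta$, and let $\bar{\mathbb Q}$ be the product of its two marginals.

\emph{Step 2: the cut function reveals little about the keys.}
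By~\eqref{eq:sqrt}, each $\sqrt{q_k}$ is Lipschitz in $\theta$. For almost every $\theta$,
\[
 \sum_b\bigl\|\nabla_\theta\sqrt{Q_\theta(b)}\bigr\|^2=\E_{b\sim Q_\theta}\sum_{k=1}^T\sum_{s=\pm1}\bigl\|\nabla_\theta\sqrt{q_k(s)}\bigr\|^2.
\]
To see this, expand the gradient of the product and sum over the responses from last to first. The cross terms vanish because $\sum_s\sqrt{q_k(s)}\,\nabla_\theta\sqrt{q_k(s)}=0$. By~\eqref{eq:sqrt} and Lemma~\ref{lem:cut}(i), the $k$th summand is at most
\[
 \frac{\cI\eta^2}4\bigl\|\nabla_\theta F_i(y_k)-\nabla_\theta F_i(x_k)\bigr\|^2\le C\cI\eta^2\bigl(\pi_i(x_k)+\pi_i(y_k)\bigr).
\]
Applying~\eqref{eq:lsi} to each $\sqrt{Q_\theta(b)}$, we obtain
\begin{equation}\label{eq:mi}
 \mathrm{KL}(\mathbb Q\,\|\,\bar{\mathbb Q})=\sum_b\operatorname{Ent}_\theta\bigl(Q_\theta(b)\bigr)\le\frac{C\cI\eta^2B}{m}\le C\delta m.
\end{equation}

\emph{Step 3: the removed wells are rarely met.}
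Define
\[
 S_k:=1-\sum_{s=\pm1}\sqrt{p_k(s)q_k(s)}=\frac12\sum_{s=\pm1}\bigl(\sqrt{p_k(s)}-\sqrt{q_k(s)}\bigr)^2,\qquad S:=\sum_{k=1}^TS_k.
\]
The number $S_k$ is a function of $\vartheta$ and $b_1,\dots,b_{k-1}$. By~\eqref{eq:sqrt},
\[
 S_k\le\frac{\cI\eta^2}{4}\Bigl((F-F_i)(x_k)^2+(F-F_i)(y_k)^2\Bigr).
\]
Let $\mathcal B:=\{S>\frac1{200}\}\cup\{\hat x\in E\}$. Under $\bar{\mathbb Q}$, the queries and the output are independent of the new keys. Therefore~\eqref{eq:hidden} gives $\E_{\bar{\mathbb Q}}S\le\frac14\cI\eta^2Be^{-m}$, and
\[
 \bar{\mathbb Q}(\mathcal B)\le50\delta m^2e^{-m}+e^{-m}\le e^{-m/2}.
\]
By~\eqref{eq:fano} and~\eqref{eq:mi}, for $m\ge20$ and small $\delta$,
\begin{equation}\label{eq:QB}
 \mathbb Q(\mathcal B)\le2C\delta+\frac{2\log2}{m}\le\frac1{10}.
\end{equation}

\emph{Step 4: return to the true function.}
Fix $\vartheta$, and let $\mathcal B_\vartheta$ be the corresponding section of $\mathcal B$. Let $\tilde P$ be the law that draws $b_k$ from $p_k$ if $S_1+\dots+S_k\le\frac1{200}$, and from $q_k$ otherwise. Along every response sequence, the numbers $S_k$ of the rounds that use $p_k$ add up to at most $\frac1{200}$. Backward induction on $k$, using $(1-s)(1-s')\ge1-s-s'$, shows that the Hellinger affinity satisfies
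\[
 \sum_b\sqrt{\tilde P(b)Q_\theta(b)}\ge1-\frac1{200}.
\]
The total variation distance between $\tilde P$ and $Q_\theta$ is thus at most $\sqrt{2/200}=\frac1{10}$. Outside $\mathcal B_\vartheta$, the laws $\tilde P$ and $P_\vartheta$ agree. Consequently,
\[
 P_\vartheta(\hat x\in E)\le P_\vartheta(\mathcal B_\vartheta)=\tilde P(\mathcal B_\vartheta)\le Q_\theta(\mathcal B_\vartheta)+\tfrac1{10}.
\]
Average over $\vartheta$ and use~\eqref{eq:QB}. Then average over the seed and the old keys. This bounds the probability of success by $\frac15$, as required.
\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $f(x):=\eta F(x/h)$, where
\begin{equation}\label{eq:scaling}
 h:=\Bigl(\frac{2\Gamma_{p+1}\eps}{\mu\gamma L_p}\Bigr)^{1/p},\qquad\eta:=\frac{2\eps h}{\mu\gamma},\qquad N:=\frac{\Delta}{3\eta}.
\end{equation}
For small $\eps$ we have $N\ge\Lambda^2$. Lemma~\ref{lem:smooth} gives $f(0)-\inf f\le\Delta$ and
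\[
 \|\nabla^{k+1}f\|\le\frac{\Gamma_{k+1}}{\Gamma_{p+1}}L_ph^{p-k},\qquad k=1,\dots,p.
\]
This bound equals $L_p$ for $k=p$, and it is at most $L_k$ for $k<p$ and small $\eps$. Since $N=O(\eps^{-2})$, we also have $\|\nabla f\|=O(\eps N^{0.499})=O(\eps^{0.002})$, which is at most $\sigma$ for small $\eps$. Hence $f\in\cF_p$ for all values of the keys.

By Lemma~\ref{lem:gradient}, $\|G\|\ge2\eps$ outside $hE$. The algorithm therefore returns a point of $hE$ with probability at least $\frac13$. After rescaling its queries, Proposition~\ref{prop:info} yields $T\ge cd^2\Delta/(\cI\eta^3)$. Substituting~\eqref{eq:scaling} proves the theorem.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:cut}(iii), the probability that a fixed list of $d^2N^6$ points meets $E$ is still at most $e^{-m}$. The proof therefore also covers algorithms that return such a list and need only one of its entries to be $\eps$-stationary. In particular, the lower bound applies to guarantees on the first stationary iterate, such as \citep[Theorem~5.1]{CSX}.
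\end{remark}

\section{Comparison-based optimization}\label{sec:opt}

\subsection{A method that attains the lower bound}

We feed the estimator of Section~\ref{sec:estimation} into a normalized momentum method. The idea of updating the momentum with gradients at extrapolated points is due to \citet{CM} for $p=2$ and to \citet{He} for general $p$. We give a short analysis with constant parameters, which allows for bias and has no logarithmic factors.

\methodbox{Comparison method with extrapolated momentum}{%
Given $h>0$, put
\[
 \delta:=\bar Lh^p,\qquad\beta:=(\delta h/d)^2,\qquad n:=\lceil\gamma\Delta/(\beta h\delta)\rceil.
\]
Let $x_0:=0$, and let $g_0$ be the average of $\lceil1/\beta\rceil$ independent copies of $\hat g_h(x_0)$. For $k=0,\dots,n-1$, let $v_k:=-g_k/\|g_k\|$, or any unit vector if $g_k=0$. Using fresh estimates, set
\[
 x_{k+1}:=x_k+\beta hv_k,\qquad g_{k+1}:=\omega_0g_k+\sum_{j=1}^p\omega_j\,\hat g_h(x_k+jhv_k).
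\]
Return a uniformly random point $\hat x$ among $x_0,\dots,x_{n-1}$.}

The method does not evaluate $\Phi$. The numbers $\gamma\Delta$ and $\bar L$ in it may be replaced by upper bounds.

\begin{theorem}\label{thm:upper}
Let Assumptions~\ref{ass:f} and~\ref{ass:link} hold, and let $d\ge1$. For small $\eps$, the method with $h=(c_p\eps/\bar L)^{1/p}$ satisfies $\E\|G(\hat x)\|\le\eps/3$. In particular, $\hat x$ is $\eps$-stationary with probability at least $\frac23$. The number of comparisons is at most
\[
 C_p\,d^2\gamma\Delta\,\bar L^{3/p}\eps^{-3-3/p}.
\]
\end{theorem}
\begin{proof}
For small $\eps$ we have $h\le h_0$ and $\beta\le\frac12$. Let $e_k:=g_k-G(x_k)$. Apply Lemma~\ref{lem:interp} to $s\mapsto G(x_k+shv_k)$, whose $(p-1)$st derivative is Lipschitz with constant $\gamma L_ph^p\le\delta$. This gives
\[
 \Bigl\|G(x_{k+1})-\sum_{j=0}^p\omega_jG(x_k+jhv_k)\Bigr\|\le C_p\beta\delta.
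\]
By Theorem~\ref{thm:estimator} and the bound $|\omega_j|\le C_p\beta$ for $j\ge1$, it follows that
\[
 e_{k+1}=\omega_0e_k+r_k+z_k,
\]
where $\|r_k\|\le C_p\beta\delta$ and the $z_k$ are martingale differences with
\[
 \E\|z_k\|^2\le C_p\beta^2d^2/h^2=C_p\beta\delta^2.
\]
The initial batch gives $\E\|e_0\|\le C_p(\delta+\sqrt\beta\,d/h)\le C_p\delta$. Unroll the recursion, using $0\le\omega_0\le1-\beta$ and the orthogonality of the $z_k$. For every $k$ we obtain
\[
 \E\|e_k\|\le\E\|e_0\|+\frac{C_p\beta\delta}{\beta}+\Bigl(\frac{C_p\beta\delta^2}{\beta}\Bigr)^{1/2}\le C_p\delta.
\]

Next, $\langle G(x_k),v_k\rangle\le-\|G(x_k)\|+2\|e_k\|$. Since $\gamma f$ has a $\gamma L_1$-Lipschitz gradient,
\[
 \gamma f(x_{k+1})\le\gamma f(x_k)-\beta h\bigl(\|G(x_k)\|-2\|e_k\|\bigr)+\tfrac12\gamma L_1\beta^2h^2.
\]
Summing over $k$ and taking expectations, we find
\[
 \E\|G(\hat x)\|\le\frac{\gamma\Delta}{n\beta h}+C_p\delta+\frac{\gamma L_1\beta h}{2}\le C_p\delta,
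\]
because $\gamma L_1\beta h\le\gamma L_1\delta^2h^3\le\delta$ for small $\eps$. As $\delta=c_p\eps$, the right-hand side is at most $\eps/3$ for a suitable $c_p$.

The method makes $p^2n+p\lceil1/\beta\rceil$ comparisons. For small $\eps$ this is at most $C_pd^2\gamma\Delta/(\delta h)^3$, which is the stated bound.
\end{proof}

Theorems~\ref{thm:lower} and~\ref{thm:upper} together give the following.

\begin{corollary}\label{cor:main}
Let $d\ge21$, and let Assumption~\ref{ass:link} hold. For small $\eps$, the optimal number of comparisons for finding an $\eps$-stationary point on $\cF_p$ with probability $\frac23$ is
\[
 \Theta\bigl(d^2\eps^{-3-3/p}\bigr),
\]
both in~\eqref{eq:D} and in~\eqref{eq:S}. The implied constants do not depend on $d$ or $\eps$.
\end{corollary}

\begin{remark}
For the Bradley--Terry link, the bounds also match in the other parameters. Up to absolute constants, the optimal number is $d^2\gamma^4L_1^3\Delta\,\eps^{-6}$ for $p=1$. For $p=2$ and $d\ge\max\{21,M_\phi\sigma^3/(\gamma L_2)\}$, it is $d^2\gamma^{5/2}L_2^{3/2}\Delta\,\eps^{-9/2}$.
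\end{remark}

\subsection{Very small dimensions}\label{sec:lowdim}

The next result shows that Theorem~\ref{thm:lower} does not extend to $d\le5$ when $p=1$. It combines grid search, as in \citep{Vavasis}, with the accumulating regularizers of \citet{AZ}. In this subsection, implied constants may depend on $d,\gamma,L_1,\Delta$.

\begin{proposition}\label{prop:lowdim}
Fix $d$, and consider the deterministic problems in $\cF_1$ with a known Bradley--Terry link. An $\eps$-stationary point can be found with probability $\frac23$ using
$(\eps^{-4}+\eps^{-d})\log^{O(1)}(1/\eps)$
comparisons.
\end{proposition}
\begin{proof}
Let $\delta:=\eps/(C\gamma\log(1/\eps))$ and $\Delta_k:=4^{-k}\Delta$. Let $n=O(\log(1/\eps))$ be the first index with $\Delta_n\le\delta^2/L_1$. Starting from $f_0:=f$ and $x_0:=0$, we define
\[
 f_{k+1}(x):=f_k(x)+\frac{\delta^2}{\Delta_k}\|x-x_k\|^2,\qquad k<n,
\]
and maintain the inequality $f_k(x_k)\le\inf f_k+\Delta_k$. Each $f_k$ has a $4L_1$-Lipschitz gradient. Since $f_{k+1}(x_k)=f_k(x_k)$, the maintained inequality gives $f_k(x_k)\le\inf f+\frac43\Delta$ by induction.

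It also shows that $f_{k+1}$ has a minimizer within distance $\Delta_k/\delta$ of $x_k$. Take a net of this ball with mesh $\sqrt{\Delta_k/(16L_1)}$. It has $O((\sqrt{\Delta_k}/\delta)^d)$ points, and at one of them $f_{k+1}$ is at most $\inf f_{k+1}+\Delta_k/8$.

At each net point $x$, estimate $\min\{f(x)-f(x_k),2\Delta\}$ to within $\Delta_k/16$. This quantity lies in $[-2\Delta,2\Delta]$, where the link is increasing and has a Lipschitz inverse. By Hoeffding's inequality, $O(\Delta_k^{-2}\log(1/\eps))$ comparisons per point make all estimates in all rounds accurate with probability $\frac23$. Let $x_{k+1}$ minimize the estimate plus the known function $f_{k+1}-f$. The truncated version of $f_{k+1}$ at $x_{k+1}$ is then at most
\[
 \inf f_{k+1}+\Delta_{k+1}<\inf f+2\Delta.
\]
So the truncation is not active at $x_{k+1}$, and the inequality is maintained.

At the end, $\|\nabla f_n(x_n)\|\le\sqrt{8L_1\Delta_n}\le3\delta$. Also $\|x_n-x_k\|\le\frac43\Delta_k/\delta$, so each regularizer has a gradient of norm at most $3\delta$ at $x_n$. Hence $\|G(x_n)\|\le3\gamma(n+1)\delta\le\eps$. The number of comparisons is of order $\sum_{k<n}\Delta_k^{d/2-2}\delta^{-d}\log(1/\eps)$, which is $O((\delta^{-4}+\delta^{-d})\log^2(1/\eps))$.
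\end{proof}

\section{Exact oracles and nonsmooth objectives}\label{sec:other}

When the oracle is exact, a single query may solve a leaf, and the factor $\lambda_\ell^2$ behind~\eqref{eq:hidden} is not needed. A smaller dimension then suffices.

\begin{theorem}\label{thm:exact}
Let $p\ge1$ and $d\ge8$, and suppose that each query returns the value and all derivatives of $f$ at the queried point. For small $\eps$, any randomized algorithm that returns a point with $\|\nabla f\|\le\eps$ with probability at least $\frac13$ on every infinitely differentiable deterministic $f\in\cF_p$ needs at least
\[
 c_p\,\Delta L_p^{1/p}\eps^{-1-1/p}
\]
queries.
\end{theorem}
\begin{proof}
Use the scaling~\eqref{eq:scaling} with $\gamma=1$. It suffices to show that $T\ge cK$ queries to $F$ are needed to return a point of $E$ with probability $\frac13$.

As in Step~1 of the proof of Proposition~\ref{prop:info}, there are a leaf $i$ and a modified algorithm whose queries have total weight at most $B=20T/K$ and which succeeds with probability more than $\frac15$. Suppose that $B\le\Lambda^{-3}$. Then $B<\lambda_0^{-1.01}$, so the modified algorithm never queries a time in $I_0$.

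Fix the seed and the old keys. Run the algorithm with answers taken from $F_i$, computing derivatives from the formula for the phase that contains the queried time. By Lemma~\ref{lem:cut}(i), the queries and the output of this run do not depend on the new keys. Since $m\ge7$ and $7\cdot0.151>1.01$, Lemma~\ref{lem:cut}(ii) shows that a query $x$ meets the support of a removed well with probability at most $\pi_i(x)$. Thus, except with probability $B$, every answer agrees with that of $F$, and the two runs coincide. The probability of success is therefore at most $B+(3N^{-0.304})^m<\frac15$. This contradiction shows that $T\ge K/(20\Lambda^3)$.
\end{proof}

The bound is attained by gradient descent for $p=1$, and by $p$th-order regularization in general \citep{Birgin}. It is the bound of \citet{CDHS}, with the dimension reduced from a power of $1/\eps$ to $8$. For $p=1$ it also answers a question of \citet{XY}: with exact values, the optimal dependence on $\Delta$ does become linear beyond a fixed dimension. There is no conflict with the faster methods on the unit cube \citep{Vavasis,BM}, because our instances extend over a distance of order $\Delta/\eps$.

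Finally, consider an $L$-Lipschitz objective that need not be differentiable. A point is \emph{$(\delta,\eps)$-Goldstein stationary} if the convex hull of the Clarke subgradients at points within distance $\delta$ contains a vector of norm at most $\eps$.

\begin{corollary}\label{cor:goldstein}
Let $d\ge21$ and $C\le\Delta/(\delta\eps)\le c(L/\eps)^2$. Suppose that a comparison-based algorithm returns a $(\delta,\eps)$-Goldstein stationary point with probability at least $\frac13$ for every $L$-Lipschitz $f$ with $f(0)-\inf f\le\Delta$. Then it makes at least $c\,d^2\Delta/(\cI\delta^3\eps^3)$ comparisons.
\end{corollary}
\begin{proof}
Take $f(x):=\eta F(x/h)$ with $h:=2\Gamma_2\delta/\mu$, $\eta:=4\eps h/\mu$, and $N:=\Delta/(3\eta)$. The hypotheses and Lemma~\ref{lem:smooth} give $N\ge\Lambda^2$, $f(0)-\inf f\le\Delta$, and $\|\nabla f\|\le L$. Outside $hE$ we have $\|\nabla f\|\ge4\eps$, while $\nabla f$ changes by at most $2\eps$ over a distance $\delta$. So every Goldstein stationary point lies in $hE$, and Proposition~\ref{prop:info} applies.
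\end{proof}

For the Bradley--Terry link with $\gamma L\delta=O(1)$ and $\Delta\ge L\delta$, \citet{Chayti} prove an upper bound of order $d^2\Delta/(\gamma^2\delta^3\eps^3)$ and a lower bound that is smaller by the factor $\Delta/(\delta\eps)$. Corollary~\ref{cor:goldstein} shows that their upper bound is optimal in the stated range.

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:link}]
The first bound follows from Taylor's theorem, because $\Phi''(0)=0$. Taylor's theorem also gives
\[
 |\Phi(t+s)+\Phi(t-s)-2\Phi(t)-s^2\Phi''(t)|\le M_\phi s^3/3.
\]
With $s=M_\phi^{-1/3}$ and $|\Phi|\le\frac12$, we obtain $|\Phi''|\le\frac73M_\phi^{2/3}$. A nonnegative function $g$ on $\R$ with $|g''|\le a$ satisfies $(g')^2\le2ag$. Taking $g=\frac12\pm\Phi$ yields
\[
 (\Phi')^2\le\tfrac{14}3M_\phi^{2/3}\bigl(\tfrac12-|\Phi|\bigr)\le\tfrac{28}3M_\phi^{2/3}\bigl(\tfrac14-\Phi^2\bigr).
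\]
For~\eqref{eq:sqrt}, let $0<a<1$. The curve $t\mapsto\bigl(\sqrt{1/2+a\Phi(t)},\sqrt{1/2-a\Phi(t)}\bigr)$ is differentiable, and its squared speed is
\[
 \frac{a^2\Phi'(t)^2}{4(\frac14-a^2\Phi(t)^2)}\le\frac{\cI}4.
\]
Integrate the speed between $s$ and $t$, and let $a\to1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
By (B1), $F_0\ge-N-\tau_J-4$ everywhere, while $F_0(0)=-N$. The term $\kappa\sqrt{1+\|z\|^2}$ is smallest at $z=0$. Hence $F(0)-\inf F\le\tau_J+4\le3N$.

In the rest of the proof, $C_k$ depends only on $k$. The derivatives of $z\mapsto\chi(\|z\|)$ and $z\mapsto\sqrt{1+\|z\|^2}$ of each order $k\ge1$ are bounded by $C_k$. These bounds do not depend on $m$, since a $k$th directional derivative involves only $z$ and $k$ further vectors.

Consider a well $w(t)W_{v(t),s(t)}(z)$ of the construction, at a time when its radius is $s$. Assign a scale $\lambda$ to it as follows. A well of a leaf has $\lambda=\lambda_0$. In a stage of level $\ell$, the well of depth $D-A$ has $\lambda=\lambda_{\ell-1}$, and the other wells have $\lambda=\lambda_\ell$. In every case $s\ge\lambda^{0.501}$, and by~\eqref{eq:depths} the depth is at most $6\lambda$.

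The parameter $\alpha$ varies over an interval of length at least $s$. In this interval, the center and the radius change by at most a constant multiple of its length. Hence, for $k\ge1$,
\[
 \|v^{(k)}\|+|s^{(k)}|\le C_ks^{1-k}\qquad\text{and}\qquad|w^{(k)}|\le C_k\lambda s^{-k}.
\]
For a well whose depth grows at rate $2$, the second bound uses $s\le\lambda$. Now rescale both $t$ and $z$ by the current radius $s$. The chain rule shows that the $k$th derivative of the well in $(t,z)$ has norm at most
\[
 C_k\lambda s^{-k}\le C_k\lambda^{1-0.501k}.
\]
At any time, at most three wells have a given scale $\lambda_\ell$. Summing over $\ell$ gives at most $C_1N^{0.499}$ for $k=1$, and at most $C_k\sum_\ell\lambda_\ell^{-0.002}\le C_k$ for $k\ge2$.

For $t\le0$ and $t\ge\tau_J$ there is a single well, with fixed center and radius $\rho_J$. Its depth is at most $6N$ and has bounded derivatives, so the same bounds hold. The remaining terms of $F$ have bounded derivatives of every order $k\ge1$.
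\end{proof}

\end{document}
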